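\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bL}{\mathbf{L}}

\title{On the sharp Aleksandrov--Bakelman--Pucci estimate and H\"older regularity for nonlocal equations with finitely many kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonlocal Schr\"odinger equation in nondivergence form
$$
\sum_{j=1}^k a_j(x)L_j\psi+V\psi=f\quad\text{on }\Om\subset\R^N.
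$$
The $L_j$ are arbitrary symmetric L\'evy operators whose sum is elliptic of order $2s$. The coefficients $a_j$ are measurable and lie between two positive constants. Our main result is that the Aleksandrov--Bakelman--Pucci estimate for $\sum_j a_jL_j$ holds with the $L^p$ norm of the data whenever $p\geq k$ and $p>N/(2s)$. Neither condition can be relaxed. Thus the role of the dimension in Aleksandrov's theorem is taken over by the number of kernels, which need not be homogeneous or absolutely continuous. We deduce H\"older estimates for $V,f\in L^p$. The proof rests on a new integral inequality on product spaces, which replaces the Monge--Amp\`ere operator and is proved by counting polynomials.
\end{abstract}

\section{Introduction}

For the fractional Schr\"odinger equation $(-\Delta)^s\psi+V\psi=f$ on $\R^N$, the natural condition for local H\"older continuity is $V,f\in L^p$ with $p>N/(2s)$. This theory is worked out by Lemm \cite{Lemm}, who also shows that for radial data the effective dimension drops to one away from the origin. It relies on the explicit Riesz kernel. In this paper we ask which integrability is needed when the term of highest order has measurable coefficients, so that no such kernel is available.

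For second order operators the answer is the Aleksandrov--Bakelman--Pucci (ABP) estimate \cite[Chapter 9]{GT}. It bounds the maximum of a subsolution by the $L^N$ norm of the right hand side, and it is the basis of the Krylov--Safonov theory \cite{KS}. Its proof uses the gradient map of a convex envelope, and this tool has no known counterpart for general nonlocal operators. Consider
\begin{equation}\label{eq:CS}
Lu(x)=\mathrm{P.V.}\int \big(u(x)-u(x+y)\big)K(x,y)\dd y,\qquad 1\leq |y|^{N+2s}K(x,y)\leq\Lam,
\end{equation}
with $K$ even in $y$. The estimate of Caffarelli and Silvestre \cite{CS09} involves suprema of the data over cubes. Guillen and Schwab \cite{GS} asked whether an $L^p$ norm suffices. They obtained a bound by a product of $L^\infty$ and $L^N$ norms for the special kernels $|y|^{-N-2s-2}\,y\cdot A(x)y$, and Kitano \cite{Kitano} treated unbounded data for operators of this type. Recently Jiang and Xu \cite{JX} constructed an operator of the form \eqref{eq:CS} for which no finite $p$ works. Some structure is therefore necessary. (Integral estimates are also the topic of the very recent preprints \cite{P1,P2}. We do not use them and have not been able to compare results in detail.)

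We show that it suffices that the operator is built from finitely many kernels, whatever they are, and we find the best exponent. That is, we consider
\begin{equation}\label{eq:L}
L=\sum_{j=1}^k a_j(x)L_j,\qquad 1\leq a_j(x)\leq\Lam,
\end{equation}
with measurable $a_j$ and symmetric L\'evy operators $L_j$. Such operators arise from Bellman and Isaacs equations with finitely many controls, and from systems of particles whose jump rates depend on the whole configuration.

\paragraph{Main results.}
The precise statements are collected in Section \ref{s:results}.

Our \textbf{first result}, Theorem \ref{thm:product}, concerns functions of $k$ groups of variables, with one L\'evy operator $A_j$ acting on each group. It says that the product $\prod_j(A_ju)_+$ obeys an integral comparison inequality of Monge--Amp\`ere type. The constant is one, and nothing is assumed about the operators beyond symmetry.

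Our \textbf{main contribution}, Theorem \ref{thm:ABP}, is the ABP estimate
$$
\sup_\Om u\leq C|\Om|^{\frac{2s}{N}-\frac1p}\|(Lu)_+\|_{L^p(\Om)}\qquad\text{for}\quad p\geq k,\quad p>\frac N{2s},
$$
where $u\leq0$ outside $\Om$. The only hypothesis is that the symbol of $\sum_jL_j$ is at least $|\xi|^{2s}$. The range of $p$ does not depend on $\Lam$. In this sense \emph{the effective dimension in the ABP estimate is the number of kernels}. If $k\leq N/(2s)$, then measurable coefficients cost no integrability at all in comparison with $(-\Delta)^s$.

As a consequence, Theorem \ref{thm:Holder} gives \textbf{H\"older estimates} for $L\psi+V\psi=f$ with $V,f\in L^p$, provided that the symbol is comparable to $|\xi|^{2s}$. The classical results in nondivergence form concern bounded data and need either a lower bound on a density \cite{BassLevin,CS09,SchwabSilvestre,Silvestre06} or a particular singular structure \cite{BassChen}. Here the L\'evy measures are arbitrary and may, for instance, be purely atomic.

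There are two \textbf{further results}.
\begin{itemize}
\item For many-body operators such as $\sum_ja_j(x)(-\Delta_{x_j})^s$, uniform ellipticity can be dropped and the estimate holds with a determinant weight, as in Aleksandrov's theorem (Theorem \ref{thm:manybody}).
\item Both conditions on $p$ are necessary, for all $N$, $k$ and $0<s<1$, even within the class \eqref{eq:CS} (Proposition \ref{prop:opt}).
\end{itemize}

\paragraph{Two local models.}
The product $\prod_j(A_ju)_+$ is familiar in two cases. If $A_j=-\partial_j^2$, then at points of concavity it dominates $\det(-D^2u)$, by Hadamard's inequality, and the integral of this determinant is the volume of a gradient image. If each $x_j$ is a complex variable and $A_j=-\Delta_{x_j}$, it dominates the complex Monge--Amp\`ere operator in the same way. Now there is no gradient map, but the integral can still be bounded from below: by Demailly's Morse inequalities \cite{Demailly}, it controls the number of holomorphic functions $P$ for which $|P|e^{nu}$ concentrates in a given region as $n\to\infty$.

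The second mechanism turns out to need no complex structure. A symmetric L\'evy operator is a limit of graph Laplacians. On any graph we can manufacture a substitute for holomorphic functions, by placing a polynomial at each vertex and imposing one linear relation for each edge. On a product of graphs we take tensor products, and the inequality becomes a comparison of dimensions.

This construction is modeled on the degeneration of algebraic curves to graphs \cite{Baker}, and it is in the spirit of the polynomial method \cite{Dvir}. The form of Theorem \ref{thm:product} and its use on level sets are inspired by the capacity methods of Bedford--Taylor \cite{BT} and Ko{\l}odziej \cite{Kol}. No result from these works is needed.

\subsection*{Organization of the paper}
\textbf{Section \ref{s:prelim}} fixes the setting and \textbf{Section \ref{s:results}} contains the statements. In \textbf{Section \ref{s:product}} we prove the product inequality, first on graphs and then for L\'evy operators. The ABP estimate is derived in \textbf{Section \ref{s:ABP}}, the H\"older estimate in \textbf{Section \ref{s:Holder}} and the many-body estimate in \textbf{Section \ref{s:many}}. Optimality is proved in the appendix.

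\section{Preliminaries}\label{s:prelim}

\subsection{Definitions}
\paragraph{L\'evy operators.}
By a \emph{L\'evy operator} on $\R^d$ we always mean a symmetric one,
$$
Av(x)=-\operatorname{tr}(\Gamma D^2v(x))+\frac12\int\big(2v(x)-v(x+y)-v(x-y)\big)\,\nu(\mathrm dy).
$$
Here $\Gamma\geq0$ is a symmetric matrix and $\nu\geq 0$ is an even measure on $\R^d\setminus\{0\}$ with $\int\min\{1,|y|^2\}\dd\nu<\infty$. The \emph{symbol} of $A$ is
$$
\Psi(\xi)=\xi\cdot\Gamma\xi+\int(1-\cos(\xi\cdot y))\,\nu(\mathrm dy).
$$
Let $C_b^\infty$ be the space of smooth functions which are bounded together with all their derivatives. For $\zeta,v\in C_b^\infty$ we have the Leibniz rule
\begin{equation}\label{eq:Leibniz}
A(\zeta v)=\zeta Av+vA\zeta-2\nabla\zeta\cdot\Gamma\nabla v-\int\big(\zeta-\zeta(\cdot+y)\big)\big(v-v(\cdot+y)\big)\,\nu(\mathrm dy).
\end{equation}

\paragraph{Conventions.}
Functions are real-valued unless stated otherwise, $t_\pm=\max\{\pm t,0\}$, and $B_R$ is the open ball of radius $R$ about the origin. A cutoff function is a function in $C_0^\infty$ with values in $[0,1]$. Throughout, $0<s\leq1$ and $1\leq p<\infty$. The symbol and the measure of $L_j$ are denoted by $\Psi_j$ and $\nu_j$.

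\subsection{Strong solutions}
The operators $L_j$ map $C_0^\infty(\R^N)$ into $L^1(\R^N)$, so $L_ju$ is a distribution for every bounded $u$. The following class corresponds to $W^{2,p}_{\mathrm{loc}}(\Om)\cap C(\overline\Om)$ in the classical theory.

\begin{defn}
For open $\Om\subset\R^N$, let $\W^p(\Om)$ be the set of bounded continuous functions $u$ on $\R^N$ such that $L_ju\in L^p_{\mathrm{loc}}(\Om)$ for all $j$. Equations and inequalities for $Lu$ are understood almost everywhere.
\end{defn}

\begin{lm}\label{lm:approx}
Let $\Om$ be bounded, let $u\in\W^p(\Om)$ with $u\leq0$ outside $\Om$, and let $\eta>0$. There are a compact set $K\subset\Om$ and $u_n\in C_b^\infty$ such that $\{u_n>0\}\subset K$, $u_n\to u-\eta$ pointwise and $L_ju_n\to L_ju$ in $L^p(K)$ for all $j$.
\end{lm}

\begin{proof}
The set $\{u\geq\eta\}$ is a compact subset of $\Om$. Let $K\subset\Om$ be a compact neighborhood of it and mollify $u-\eta$. Mollification commutes with $L_j$.
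\end{proof}

\subsection{The resolvent of a L\'evy operator}

\begin{lm}\label{lm:res}
Let $A$ be a L\'evy operator on $\R^d$ with $\Psi(\xi)\geq\lambda|\xi|^{2s}$, $\lambda>0$. Let $\kappa>0$, $r\geq1$ and $r>d/(2s)$. For $0\leq g\in C_b^\infty\cap L^r$, the function $\vp=(A+\kappa)^{-1}g$ lies in $C_b^\infty$ and
$$
0\leq\vp\leq C_0\,\kappa^{\frac d{2sr}-1}\|g\|_{L^r},\qquad C_0=C_0(d,s,r,\lambda).
$$
\end{lm}

\begin{proof}
We have $\vp=\int_0^\infty e^{-\kappa t}\mu_t*g\dd t$, where $\mu_t$ is the probability measure with characteristic function $e^{-t\Psi}$. By Fourier inversion, $\mu_t$ has a density bounded by $Ct^{-d/(2s)}$. Its $L^{r'}$ norm is therefore at most $Ct^{-d/(2sr)}$. Apply H\"older's inequality and integrate in $t$.
\end{proof}

\section{Main results}\label{s:results}

\subsection{An inequality on product spaces}
We write points of $(\R^d)^k$ as $x=(x_1,\dots,x_k)$.

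\begin{thm}\label{thm:product}
For $1\leq j\leq k$, let $A_j$ be a L\'evy operator on $\R^d$, acting in the variable $x_j$, and let $c_j,h_j\geq0$. Let $B\subset\R^d$ be a ball. Suppose that $\phi_j\in C_b^\infty((\R^d)^k)$ depends only on $x_j,\dots,x_k$ and satisfies
$$
0\leq\phi_j\leq h_j\ \text{ everywhere},\qquad A_j\phi_j+c_j\geq0\ \text{ on }B^k.
$$
Set $h=h_1+\dots+h_k$. Then every $u\in C_b^\infty((\R^d)^k)$ with $\{u>0\}\subset B^k$ satisfies
\begin{equation}\label{eq:product}
\int_{\{u>h\}}\prod_{j=1}^k(A_j\phi_j+c_j)\dd x\leq\int_{\{u>0\}}\prod_{j=1}^k(A_ju+c_j)_+\dd x.
\end{equation}
\end{thm}

\begin{rmk}
Two features matter below. The integrand on the right vanishes as soon as one of the numbers $A_ju+c_j$ is negative. Moreover, nothing is required of $A_i\phi_j$ for $i\neq j$, so each $\phi_j$ can be found by solving a \emph{linear} equation.
\end{rmk}

\paragraph{Proof strategy.}
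We prove the inequality for arbitrary finite weighted graphs (Proposition \ref{prop:graph}).
\begin{itemize}
\item From the $\phi_j$ we build vector spaces of glued polynomials whose dimension is, after normalization, at least the left hand side.
\item We rescale these spaces by the weight $t^u$ and let $t\to\infty$. The limit space splits over the vertices, and counting zeros bounds its dimension by the right hand side.
\end{itemize}

\subsection{The ABP estimate and H\"older continuity}

\begin{thm}\label{thm:ABP}
Let $L_1,\dots,L_k$ be L\'evy operators on $\R^N$ with $\sum_j\Psi_j(\xi)\geq|\xi|^{2s}$, and let $L$ be given by \eqref{eq:L}. Assume that
\begin{equation}\label{eq:range}
p\geq k\qquad\text{and}\qquad p>\frac N{2s}.
\end{equation}
Let $\Om\subset\R^N$ be open and bounded. If $u\in\W^p(\Om)$ satisfies $Lu\leq f$ in $\Om$ and $u\leq0$ outside $\Om$, then
\begin{equation}\label{eq:ABP}
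\sup_\Om u\leq C|\Om|^{\frac{2s}N-\frac1p}\|f_+\|_{L^p(\Om)},\qquad C=C(N,s,k,p,\Lam).
\end{equation}
\end{thm}

\begin{thm}\label{thm:Holder}
Let $L$ and $p$ be as in Theorem \ref{thm:ABP}. Assume in addition that $s<1$ and $\sum_j\Psi_j(\xi)\leq\Lam|\xi|^{2s}$. If $V,f\in L^p(B_1)$ and $\psi\in\W^p(B_1)$ solves $L\psi+V\psi=f$ in $B_1$, then
$$
\|\psi\|_{C^{0,\alpha}(B_{1/2})}\leq C\Big(\big(1+\|V\|_{L^p(B_1)}\big)\|\psi\|_{L^\infty(\R^N)}+\|f\|_{L^p(B_1)}\Big).
$$
The constants $\alpha>0$ and $C$ depend only on $N,s,k,p,\Lam$.
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The individual $L_j$ may be degenerate. In Theorem \ref{thm:ABP} they may also have different orders, and some may be local. For $L_j=-\partial_j^2$ and $k=N$ we recover Aleksandrov's exponent $p=N$.
\item Both theorems apply to \eqref{eq:CS} when $K(x,y)=\sum_{j=1}^k\theta_j(x)K_j(y)$, where $\theta_j\geq0$, $\sum_j\theta_j=1$, and the $K_j$ are even and obey the bounds in \eqref{eq:CS}. This is the form of a Bellman or Isaacs operator with $k$ kernels, evaluated at a given function. Indeed, the kernels
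$$
K_j'=K_j-\frac1{2k\Lam}\sum_iK_i\geq\frac12|y|^{-N-2s}
\qquad\text{satisfy}\qquad
K=\sum_j\Big(\theta_j+\frac1{k(2\Lam-1)}\Big)K_j',
$$
which is of the form \eqref{eq:L} up to a constant factor.
\item In contrast with the exponent $2s-N/p$ for the fractional Laplacian \cite{Lemm}, we do not determine the best $\alpha$.
\end{enumerate}
\end{rmk}

\paragraph{Proof strategy.}
The $L_j$ all act on the same variable. We separate them by passing to the function $u(y_1+\dots+y_k)$ on $(\R^N)^k$. Theorem \ref{thm:product}, applied at one well chosen level, then gives \eqref{eq:ABP}. Theorem \ref{thm:Holder} follows by the method of Krylov and Safonov, with a barrier that uses only the symbol.

\subsection{Further results}

\begin{thm}[Many-body operators]\label{thm:manybody}
Let $N=kd$ and let $L_j$ be a L\'evy operator on $\R^d$, acting in $x_j$, whose symbol is at least $|\xi_j|^{2s}$. Assume \eqref{eq:range}. If $\Om\subset B_R$ is open, $u\in\W^p(\Om)$ and $u\leq0$ outside $\Om$, then
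$$
\sup_\Om u\leq CR^{2s-\frac Np}\Big\|\prod_{j=1}^k(L_ju)_+^{1/k}\Big\|_{L^p(\Om)},\qquad C=C(d,s,k,p).
$$
In particular, if $\sum_ja_jL_ju\leq f$ in $\Om$ with arbitrary measurable $a_j>0$, then
$$
\sup_\Om u\leq CR^{2s-\frac Np}\big\|f_+/(a_1\cdots a_k)^{1/k}\big\|_{L^p(\Om)}.
$$
\end{thm}

For example, for $k$ particles in $\R^3$ with kinetic energies $\sqrt{-\Delta_{x_j}}$, the condition is $p>3k$, exactly as for constant coefficients.

\begin{prop}[Optimality]\label{prop:opt}
Let $N,k\geq1$ and $0<s<1$, and suppose that \eqref{eq:range} fails. There are $\Lam\geq1$ and L\'evy operators with $\sum_{j=1}^kL_j=(-\Delta)^s$ such that \eqref{eq:ABP}, with $\Om=B_1$, does not hold with any constant that is independent of $u$ and of the coefficients $a_j\in[1,\Lam]$.
\end{prop}

\paragraph{Proof strategy.}
We distribute the length scales of the kernel of $(-\Delta)^s$ cyclically among the $L_j$. Oscillations at suitable frequencies then change one of the functions $L_ju$ and hardly affect the others. This allows a laminate construction for separately convex functions, of the kind used in \cite{CFM}.

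\section{Proof of Theorem \ref{thm:product}}\label{s:product}

For $1\leq j\leq k$, let $X_j$ be a finite set with weights $w_j(x,y)=w_j(y,x)\geq0$ and Laplacian
$$
\mathsf A_jv(x)=\sum_{y\in X_j\setminus\{x\}}w_j(x,y)\big(v(x)-v(y)\big).
$$
Let $D_j\subset X_j$ and put $X=\prod_jX_j$, $D=\prod_jD_j$. On functions on $X$, the operator $\mathsf A_j$ acts in the $j$th variable.

\begin{prop}\label{prop:graph}
Let $c_j,h_j\geq0$ and $h=\sum_jh_j$. Suppose that $\phi_j:X\to[0,h_j]$ depends only on $x_j,\dots,x_k$ and that $\mathsf A_j\phi_j+c_j\geq0$ on $D$. If $u:X\to\R$ and $\{u>0\}\subset D$, then
$$
\sum_{\{u>h\}}\prod_j(\mathsf A_j\phi_j+c_j)\leq\sum_{\{u>0\}}\prod_j(\mathsf A_ju+c_j)_+.
$$
\end{prop}

\subsection{Polynomials on one graph}
Let $\Sigma$ be the finite set of all differences $v(x)-v(y)$ with $x,y\in X$ and $v\in\{u,\phi_1,\dots,\phi_k\}$. Fix $T>0$ with $\Sigma\subset[-T,T]$, and an integer $n\geq1$. In this subsection we work on one factor $X_j$. We call $v:X_j\to\R$ \emph{admissible} if all its differences lie in $\Sigma$. Freezing all variables but $x_j$ in $u$ or in $\phi_j$ gives admissible functions.

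\paragraph{Edges.}
Join each pair of distinct points $x,y\in X_j$ by $m=\lfloor2Tnw_j(x,y)\rfloor$ parallel edges. Fix an order of the pair and call the ends of these edges $e^+$ and $e^-$ accordingly. Give the $m$ edges \emph{thresholds} $\tau_e\notin\Sigma$, one in each of the $m$ equal subintervals of $[-T,T]$. An admissible $v$ \emph{assigns} the edge $e$
$$
\text{to }e^+\ \text{ if }v(e^+)-v(e^-)<\tau_e,\qquad\text{to }e^-\ \text{ if }v(e^+)-v(e^-)>\tau_e.
$$
Among the edges between $x$ and $y$, the number assigned to $x$ differs by at most $2$ from
$$
nw_j(x,y)\big(T-(v(x)-v(y))\big).
$$
This holds for either order of the pair, and it is here that we use the symmetry of the weights. Define
$$
r_j(x)=\Big\lceil nc_j+nT\sum_{y\neq x}w_j(x,y)\Big\rceil+2|X_j|\qquad\text{for }x\in D_j,
$$
and let $r_j(x)$ be the number of edges at $x$ for $x\notin D_j$. Set
$$
\rho_{j,v}(x)=r_j(x)-\#\{\text{edges which $v$ assigns to }x\}.
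$$
Then $\rho_{j,v}\geq0$ outside $D_j$, while
\begin{equation}\label{eq:rho}
n(\mathsf A_jv+c_j)\leq\rho_{j,v}\leq n(\mathsf A_jv+c_j)+4|X_j|+1\qquad\text{on }D_j.
\end{equation}

\paragraph{Gluing.}
Let $W_j$ be the space of families $P=(P_x)_{x\in X_j}$, where $P_x$ is a real polynomial in one variable of degree less than $r_j(x)$. We give it the Euclidean norm of the coefficients. Attach distinct negative numbers $z_e$ to the edges. For $t>1$ define the subspace
$$
H_j(t)=\big\{P\in W_j:\ P_{e^-}(z_e)=t^{\tau_e}P_{e^+}(z_e)\text{ for every edge }e\big\}.
$$
If $v$ is admissible and $Q_x=t^{v(x)}P_x$, the relation for $e$ reads
$$
Q_{e^+}(z_e)=t^{v(e^+)-v(e^-)-\tau_e}Q_{e^-}(z_e).
$$
Thus, if $v$ assigns $e$ to $x$ and $y$ is the other end, it takes the form
\begin{equation}\label{eq:relation}
Q_x(z_e)=t^{-\gamma}Q_y(z_e),\qquad\gamma=|v(e^+)-v(e^-)-\tau_e|>0.
\end{equation}
As $t\to\infty$, each edge forces a zero at the vertex to which it is assigned.

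\begin{lm}[Interpolation]\label{lm:interp}
Let $\phi:X_j\to[0,h_j]$ be admissible with $\rho_{j,\phi}\geq0$ on $X_j$, and let
$$
I_\phi=\{(x,i)\in X_j\times\Z:\ 1\leq i\leq\rho_{j,\phi}(x)\}.
$$
For all large $t$ and every $(x,i)\in I_\phi$ there is $P\in H_j(t)$ such that $P_x(i)=1$, $P_{x'}(i')=0$ for all other $(x',i')\in I_\phi$, and $\|P\|\leq Ct^{h_j}$ with $C$ independent of $t$.
\end{lm}

\begin{proof}
Consider the linear map which sends $Q\in W_j$ to the following numbers: the difference of the two sides of \eqref{eq:relation}, with $v=\phi$, for every edge, and the values $Q_{x'}(i')$ for $(x',i')\in I_\phi$. As $t\to\infty$ it converges to the map which evaluates each $Q_{x'}$ at exactly $r_j(x')$ distinct points. The latter is an isomorphism. So for large $t$ our map is invertible, with uniformly bounded inverse.

Prescribe $Q_x(i)=t^{\phi(x)}$ and let all other data vanish. Then $\|Q\|\leq Ct^{h_j}$. The family $P_y=t^{-\phi(y)}Q_y$ lies in $H_j(t)$ and has the required values. Since $\phi\geq0$, we have $\|P\|\leq\|Q\|$.
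\end{proof}

\subsection{Counting dimensions on the product}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
An element of $W=W_1\otimes\dots\otimes W_k$ is a family $P=(P_x)_{x\in X}$ of polynomials in $(z_1,\dots,z_k)$, where $P_x$ has degree less than $r_j(x_j)$ in $z_j$. Let $H(t)=H_1(t)\otimes\dots\otimes H_k(t)$. For $v\in\{u,\phi_j\}$ and $x\in X$, we define $\rho_{j,v}(x)$ by freezing all variables but $x_j$. Let
$$
I=\big\{(x,i)\in X\times\Z^k:\ u(x)>h,\ \ 1\leq i_j\leq\rho_{j,\phi_j}(x)\text{ for all }j\big\}.
$$
We claim that
\begin{equation}\label{eq:count}
|I|\leq\sum_{\{u>0\}}\prod_j(\rho_{j,u})_+.
\end{equation}
In view of \eqref{eq:rho}, dividing by $n^k$ and letting $n\to\infty$ then proves the proposition. To prove \eqref{eq:count}, fix $n$ and assume $I\neq\emptyset$. The constants below do not depend on $t$.

\emph{Step 1: A subspace of dimension $|I|$.}
Let $(x,i)\in I$, so that $x\in D$. For each $j$, the function $\phi_j(\cdot,x_{j+1},\dots,x_k)$ satisfies the hypothesis of Lemma \ref{lm:interp}, by \eqref{eq:rho}. Apply the lemma to it and to the index $(x_j,i_j)$. Let $P^{x,i}\in H(t)$ be the tensor product of the resulting $k$ families. Then $P^{x,i}_x(i)=1$ and $\|P^{x,i}\|\leq Ct^h$.

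Let $(x',i')\in I$ be different from $(x,i)$, and let $j$ be the largest index with $(x_j',i_j')\neq(x_j,i_j)$. The coordinates of $x$ and $x'$ after the $j$th agree, and $\phi_j$ does not depend on those before the $j$th. Hence $(x_j,i_j)$ and $(x_j',i_j')$ belong to the same index set in Lemma \ref{lm:interp}. The $j$th factor of $P^{x,i}_{x'}(i')$ therefore vanishes.

It follows that the $P^{x,i}$ span a subspace $S(t)\subset H(t)$ of dimension $|I|$, and that $P=\sum_{(x,i)\in I}P_x(i)P^{x,i}$ for $P\in S(t)$. In particular
\begin{equation}\label{eq:norm}
\|P\|\leq Ct^h\max_{\{u>h\}}\|P_x\|\qquad\text{for all }P\in S(t).
\end{equation}

\emph{Step 2: The limit $t\to\infty$.}
Let $\tilde S(t)$ be the image of $S(t)$ under the map $P\mapsto Q$, $Q_x=t^{u(x)}P_x$. Choose an orthonormal basis of each $\tilde S(t)$. Along a sequence $t\to\infty$ these bases converge, and their limit spans a subspace $S_\infty\subset W$ of dimension $|I|$.

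Let $h'>h$ be the minimum of $u$ over $\{u>h\}$. If $u(x)\leq0$ and $Q\in\tilde S(t)$, then \eqref{eq:norm} gives
$$
\|Q_x\|\leq\|P\|\leq Ct^{h-h'}\|Q\|.
$$
So every $Q\in S_\infty$ has $Q_x=0$ whenever $u(x)\leq0$.

Now fix $x\in X$ and $j$. Let $e$ be an edge of $X_j$ which is assigned to $x_j$ by the function obtained from $u$ by freezing the other coordinates of $x$. Let $y\in X$ arise from $x$ by moving $x_j$ to the other end of $e$. Elements of $H(t)$ satisfy the relations of $H_j(t)$ in the $j$th variable. As in \eqref{eq:relation}, every $Q\in\tilde S(t)$ therefore satisfies
$$
Q_x|_{z_j=z_e}=t^{-\gamma}Q_y|_{z_j=z_e}
$$
with $\gamma>0$, as an identity between polynomials in the remaining variables. For $Q\in S_\infty$, we conclude that $Q_x$ is divisible by $z_j-z_e$.

These linear factors are distinct. After dividing by all of them, we are left with a polynomial of degree less than $\rho_{j,u}(x)$ in $z_j$, for every $j$. Hence $Q_x$ lies in a fixed space of dimension $\prod_j(\rho_{j,u}(x))_+$. Summing over $\{u>0\}$ gives \eqref{eq:count}.
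\end{proof}

\subsection{From graphs to L\'evy operators}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We first approximate a L\'evy operator $A$ by difference operators. Write $\Gamma=\sum_iq_iq_i^T$. Given $\eta>0$, replace the local part by atoms of mass $\eta^{-2}$ at the points $\pm\eta q_i$, and restrict $\nu$ to $\{\eta\leq|y|\leq1/\eta\}$. This produces a finite, even, compactly supported measure. Push it forward by rounding each coordinate towards zero to a multiple of $\delta$. The result is an even, finitely supported measure $\nu'$ on $\delta\Z^d$. By Taylor's formula, the operator
$$
A'v(x)=\int\big(v(x)-v(x+y)\big)\,\nu'(\mathrm dy)
$$
satisfies $\|A'v-Av\|_{L^\infty}\leq(\omega(\eta)+C_\eta\delta)\|v\|_{C^3}$, where $\omega(\eta)\to0$ as $\eta\to0$.

Given $\eps>0$, choose $\eta$ and then $\delta$ so that $|A_j'u-A_ju|\leq\eps$ and $|A_j'\phi_j-A_j\phi_j|\leq\eps$ everywhere, for all $j$. For $\theta=(\theta_1,\dots,\theta_k)\in[0,\delta)^{dk}$, let $X_j$ be the intersection of $\theta_j+\delta\Z^d$ with a ball that contains $B$ and $B+\operatorname{supp}\nu_j'$. Put $D_j=X_j\cap B$ and $w_j(x,y)=\nu_j'(\{y-x\})$. Then $\mathsf A_j=A_j'$ at points of $D$. Proposition \ref{prop:graph}, with $c_j+\eps$ in place of $c_j$, yields
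$$
\sum_{\{u>h\}\cap(\theta+\delta\Z^{dk})}\prod_j(A_j\phi_j+c_j)\leq\sum_{\{u>0\}\cap(\theta+\delta\Z^{dk})}\prod_j(A_ju+c_j+2\eps)_+.
$$
Integrate over $\theta$ and let $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:ABP}}\label{s:ABP}

Set $\beta=2s/N-1/p>0$. Replace $L_1$ by $L_1+(2\Lam)^{-1}\sum_{j\geq2}L_j$, and $a_j$ by $a_j-a_1/(2\Lam)$ for $j\geq2$. This does not change $L$. In this section we may therefore assume that
$$
\Psi_1(\xi)\geq(2\Lam)^{-1}|\xi|^{2s},\qquad \tfrac12\leq a_j\leq\Lam.
$$

\subsection{Separating the variables}

\begin{lm}\label{lm:level}
Let $w\in C_b^\infty(\R^N)$ and $h>0$. Suppose that $E=\{w>h\}$ is nonempty, $E'=\{w>0\}$ is bounded, and $|E'|\leq K|E|$. Then
$$
h\leq C|E'|^\beta\|(Lw)_+\|_{L^p(E')},\qquad C=C(N,s,k,p,\Lam,K).
$$
\end{lm}

\begin{proof}
Let $g$ be a cutoff function supported in $E'$ with $g=1$ on $E$. Let $b>0$ be a constant to be chosen, let $C_0$ be the constant in Lemma \ref{lm:res} for $L_1$ and $r=p$, and define $\kappa>0$ by
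\begin{equation}\label{eq:kappa}
C_0\big(\kappa^{N/(2s)}|E'|\big)^{1/p}=1/b.
\end{equation}
Put $c=\kappa h$ and $\vp=bc\,(L_1+\kappa)^{-1}g$. By Lemma \ref{lm:res},
$$
0\leq\vp\leq h,\qquad L_1\vp+c=bcg+\kappa(h-\vp)\geq bcg.
$$

For $y\in(\R^N)^k$ write $\bar y=y_1+\dots+y_k$. Let $\zeta$ be a cutoff function supported in $B_2$ with $\zeta=1$ on $B_1$, and set
$$
U(y)=Z(y)w(\bar y),\qquad Z(y)=\prod_{j\geq2}\zeta(y_j/R).
$$
The set $\{U>0\}$ is bounded. We apply Theorem \ref{thm:product} to $U$, where $A_j$ is $L_j$ acting in $y_j$. We take $c_j=c$ for all $j$, $\phi_1(y)=\vp(\bar y)$, $h_1=h$, and $\phi_j=0$, $h_j=0$ for $j\geq2$.

The set $\{U>h\}$ contains all $y$ with $\bar y\in E$ and $y_2,\dots,y_k\in B_R$. So the left side of \eqref{eq:product} is at least $bc^k|E||B_R|^{k-1}$.

By \eqref{eq:Leibniz} and dominated convergence, $A_jU(y)-Z(y)(L_jw)(\bar y)\to0$ uniformly as $R\to\infty$. Let $R$ be large. At a point where all the numbers $A_iU+c$ are positive, we then have
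$$
\tfrac12(A_jU+c)\leq\sum_ia_i(\bar y)(A_iU+c)\leq(Lw)_+(\bar y)+2k\Lam c
$$
for each $j$. At all other points the integrand on the right of \eqref{eq:product} vanishes. Moreover, $U(y)>0$ implies $\bar y\in E'$ and $y_2,\dots,y_k\in B_{2R}$. Dividing by $|B_R|^{k-1}$, we obtain
$$
bc^k|E|\leq C_1\Big(\int_{E'}(Lw)_+^k\dd x+c^k|E'|\Big),\qquad C_1=C_1(N,k,\Lam).
$$
Choose $b=2C_1K$. The last term is absorbed, and H\"older's inequality with $p\geq k$ gives
$$
\kappa h=c\leq|E'|^{-1/p}\|(Lw)_+\|_{L^p(E')}.
$$
By \eqref{eq:kappa}, $\kappa^{-1}=C|E'|^{2s/N}$. This proves the lemma.
\end{proof}

\subsection{Conclusion}
It remains to find a level at which the doubling condition holds.

\begin{lm}\label{lm:choice}
Let $u\in C_b^\infty(\R^N)$ be such that $\{u>0\}$ is bounded and nonempty. Put $M=\max u$ and $m(t)=|\{u>M-t\}|$. For every $\beta>0$ there is $t\in(0,M]$ with
$$
m(t)\leq Km(t/2),\qquad m(t)^\beta\leq2^\beta\,\frac tM\,m(M)^\beta,\qquad K=K(N,\beta).
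$$
\end{lm}

\begin{proof}
Let $\gamma=\max\{N,1/\beta\}$. Since $u$ is Lipschitz, $m(t)t^{-N}$ is bounded below by a positive number on $(0,M]$. Hence so is $m(t)t^{-\gamma}$. Choose $t$ at which this last function is at most twice its infimum. Comparison with $t/2$ and with $M$ gives $m(t)\leq2^{\gamma+1}m(t/2)$ and $m(t)\leq2(t/M)^\gamma m(M)$. Finally use $\gamma\beta\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ABP}]
By Lemma \ref{lm:approx} it suffices to show
$$
M\leq C\,|\{u>0\}|^\beta\,\|(Lu)_+\|_{L^p(\{u>0\})}
$$
for $u$ as in Lemma \ref{lm:choice}. Take $t$ from that lemma and apply Lemma \ref{lm:level} to $w=u-M+t$ and $h=t/2$. We get
$$
t\leq Cm(t)^\beta\|(Lu)_+\|_{L^p(\{u>0\})}\leq C'\frac tM\,m(M)^\beta\|(Lu)_+\|_{L^p(\{u>0\})}.
$$
Cancelling $t$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:Holder}}\label{s:Holder}

The hypotheses are invariant under translations and under the scaling $\Psi_j\mapsto\rho^{2s}\Psi_j(\cdot/\rho)$. We keep the letter $L$ for rescaled operators. Since $s<1$, the upper bound on the symbols excludes local parts. Let $\nu=\sum_j\nu_j$. Averaging that bound over $|\xi|\leq1/\rho$ gives the first of the inequalities
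\begin{equation}\label{eq:moments}
\int\min\{1,|y|^2/\rho^2\}\dd\nu\leq C\rho^{-2s},\qquad\int_{|y|\geq\rho}|y|^s\dd\nu\leq C\rho^{-s},
\end{equation}
and the second follows by dyadic summation.

\subsection{Lower bounds for supersolutions}

\begin{lm}\label{lm:dense}
There are $\eps_0,\delta_0\in(0,1)$ with the following property. If $v\in\W^p(B_2)$ is nonnegative on $\R^N$, $\|(Lv)_-\|_{L^p(B_2)}\leq\eps_0$ and $|\{v<1\}\cap B_1|\leq\eps_0|B_1|$, then $v\geq\delta_0$ on $B_1$.
\end{lm}

\begin{proof}
Let $\zeta$ be a cutoff function supported in $B_1$ with $\zeta=1$ on $B_{1/2}$. By \eqref{eq:moments}, $|L\zeta|\leq C$. Theorem \ref{thm:ABP} on the set $\{v<1\}\cap B_1$ gives $\zeta-v\leq C\eps_0^{2s/N-1/p}$. For small $\eps_0$ we thus have $v\geq1/2$ on $\overline{B_{1/2}}$.

Next let $G(x)=e^{-b|x|^2}$. Using $\cosh\tau-1\geq1-\cos\tau$, we find
\begin{align*}
\frac{G(x+y)+G(x-y)}{2G(x)}-1&=e^{-b|y|^2}\big(\cosh(2bx\cdot y)-1\big)-\big(1-e^{-b|y|^2}\big)\\
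&\geq1-\cos(2bx\cdot y)-3\min\{1,b|y|^2\}.
\end{align*}
For $|x|\geq1/2$, this and \eqref{eq:moments} imply
$$
-\frac{LG(x)}{G(x)}\geq\sum_j\Psi_j(2bx)-Cb^s\geq b^{2s}-Cb^s.
$$
Fix $b$ so that the right side is nonnegative. The function $\frac12(G-e^{-4b})-v$ is nonpositive outside the annulus $\{1/2<|x|<2\}$. By Theorem \ref{thm:ABP} it is at most $C\eps_0$ everywhere. For small $\eps_0$ the claim follows with $\delta_0=\frac14(e^{-b}-e^{-4b})$.
\end{proof}

The next step is the covering argument of Krylov and Safonov \cite{KS}.

\begin{lm}\label{lm:half}
There are $\eps_1,\delta_1\in(0,1)$ with the following property. If $v\in\W^p(B_2)$ is nonnegative on $\R^N$, $\|(Lv)_-\|_{L^p(B_2)}\leq\eps_1$ and $|\{v\geq1\}\cap B_1|\geq|B_1|/2$, then $v\geq\delta_1$ on $B_1$.
\end{lm}

\begin{proof}
Fix $m_0$ with $(1+5^{-N}\eps_0)^{m_0}>2$, and put $\delta_1=\delta_0^{m_0}$ and $\eps_1=\delta_1\eps_0$. Let $E_m=\{v\geq\delta_0^m\}\cap B_1$.

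Suppose that $0\leq m<m_0$ and $|B_1\setminus E_m|>\eps_0|B_1|$. Let $x\in E_m$ be a density point. The balls of radius $\rho\in(0,1]$ and center $(1-\rho)x$ contain $x$, they lie in $B_1$, and their doubles lie in $B_2$. By continuity in $\rho$, one of them, say $B'$, satisfies $|B'\setminus E_m|=\eps_0|B'|$. Rescaling $B'$ to $B_1$ multiplies the $L^p$ norm of the data by $\rho^{2s-N/p}\leq1$. So Lemma \ref{lm:dense} applies to $\delta_0^{-m}v$ and gives $B'\subset E_{m+1}$.

By Vitali's lemma, there are disjoint balls of this kind of total measure at least $5^{-N}|E_m|$. Hence $|E_{m+1}|\geq(1+5^{-N}\eps_0)|E_m|$. This cannot hold for all $m<m_0$. Therefore $|B_1\setminus E_m|\leq\eps_0|B_1|$ for some $m<m_0$, and Lemma \ref{lm:dense} gives $v\geq\delta_0^{m+1}\geq\delta_1$ on $B_1$.
\end{proof}

\subsection{Decay of the oscillation}
We iterate and control the tails as in \cite{Silvestre06}.

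\begin{proof}[Proof of Theorem \ref{thm:Holder}]
Move $V\psi$ to the right hand side. After translating, rescaling and normalizing, it suffices to prove $|\psi(x)-\psi(0)|\leq C|x|^\alpha$ when $|\psi|\leq1/2$ on $\R^N$ and $\|L\psi\|_{L^p(B_1)}\leq\eps_1/4$.

Let $0<\theta\leq1/4$ and $0<\alpha\leq\min\{s,2s-N/p\}$ be chosen below. We construct nested closed intervals $J_m\supset\psi(B_{\theta^m})$ of length $\theta^{m\alpha}$, starting from $J_0=[-1/2,1/2]$. Given $J_0,\dots,J_m$, put
$$
v(x)=2\theta^{-m\alpha}\big(\psi(\theta^{m+1}x)-\min J_m\big).
$$
Replacing $v$ by $2-v$ if necessary, we have $|\{v\geq1\}\cap B_1|\geq|B_1|/2$. Moreover $\|Lv\|_{L^p(B_2)}\leq\eps_1/2$, and $0\leq v\leq2$ on $B_{1/\theta}$.

If $\theta^{-l}\leq|x|<\theta^{-l-1}$ with $l\geq1$, then $\psi(\theta^{m+1}x)\in J_{(m-l)_+}$. Hence $v_-(x)\leq2\theta^{-l\alpha}\leq2|x|^s$. By \eqref{eq:moments},
$$
|Lv_-|\leq C\int_{|y|\geq1/(2\theta)}|y|^s\dd\nu\leq C'\theta^s\qquad\text{on }B_2.
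$$
Fix $\theta$, independently of $\alpha$, so that $\|Lv_-\|_{L^p(B_2)}\leq\eps_1/2$. Lemma \ref{lm:half} applies to $v_+=v+v_-$ and gives $v\geq\delta_1$ on $B_1$. The oscillation of $\psi$ on $B_{\theta^{m+1}}$ is thus at most $(1-\delta_1/2)\theta^{m\alpha}$. If $\alpha$ is so small that $\theta^\alpha\geq1-\delta_1/2$, we can choose $J_{m+1}$. This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{thm:manybody}}\label{s:many}

The second assertion follows from the first by the inequality of arithmetic and geometric means. By scaling and Lemma \ref{lm:approx}, it suffices to consider $u\in C_b^\infty$ with $\emptyset\neq\{u>0\}\subset B_1$ and to bound $M=\max u$ by a constant times
$$
F=\Big\|\prod_j(L_ju)_+^{1/k}\Big\|_{L^p(\{u>0\})}.
$$
If $d<2s$, let $r=1$. Otherwise fix $r$ with $d/(2s)<r<p/k$. Let $m(t)$ be as in Lemma \ref{lm:choice}. We claim that
\begin{equation}\label{eq:cap}
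t^k\,m(t/2)^{1-1/r}\leq C\,m(t)^{1-k/p}F^k\qquad\text{for }0<t\leq M.
\end{equation}
This suffices. If $d<2s$, take $t=M$. Otherwise take $t$ from Lemma \ref{lm:choice} with $\beta=1/(kr)-1/p$. Then \eqref{eq:cap} gives $t\leq Cm(t)^\beta F\leq C'(t/M)F$.

To prove \eqref{eq:cap}, let $E=\{u>M-t/2\}$ and let $\chi$ be a cutoff function supported in $E$ with $|\{\chi=1\}|\geq|E|/2$. Define
$$
\mu_0=\chi+|E|e^{-\pi|x|^2},\qquad\mu_j=\int\mu_0\dd x_1\cdots\mathrm dx_j,\qquad g_j=(\mu_{j-1}/\mu_j)^{1/r}.
$$
The function $g_j$ is smooth and depends only on $x_j,\dots,x_k$. Outside a compact set of these variables, it is the product of $e^{-\pi|x_j|^2/r}$ and a smooth function of $x_{j+1},\dots,x_k$ which is constant near infinity. So $g_j\in C_b^\infty$. By construction,
$$
\int g_j^r\dd x_j=1,\qquad\prod_jg_j=(\mu_0/\mu_k)^{1/r}\geq(2|E|)^{-1/r}\quad\text{on }\{\chi=1\}.
$$
Let $\vp_j=(L_j+1)^{-1}g_j$, with the resolvent acting in $x_j$. Then $\vp_j\in C_b^\infty$, and $0\leq\vp_j\leq C_0$ by Lemma \ref{lm:res}. Fix a unit vector $e\in\R^d$ and set
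$$
\phi_j=\frac t{10kC_0}\Big(\vp_j+2C_0\big(1+\cos(e\cdot x_j)\big)\Big).
$$
We have $0\leq\phi_j\leq t/(2k)$. For $|x_j|<1$, the lower bound on the symbol gives $L_j\cos(e\cdot x_j)\geq\cos1>1/2$, and hence $L_j\phi_j\geq tg_j/(10kC_0)$.

Apply Theorem \ref{thm:product} to $u-M+t$, with $c_j=0$ and $h_j=t/(2k)$. The left side of \eqref{eq:product} is at least $C^{-1}t^k|E|^{1-1/r}$. By H\"older's inequality the right side is at most $m(t)^{1-k/p}F^k$. This is \eqref{eq:cap}. \qed

\appendix
\section{Proof of Proposition \ref{prop:opt}}

If $p\leq N/(2s)$, take $L_j=k^{-1}(-\Delta)^s$ and $a_j=1$. The Green function of $B_1$ with pole at the origin behaves like $|x|^{2s-N}$ near the pole, or like $\log(1/|x|)$ if $N=2s$. It does not lie in $L^{p'}$, so \eqref{eq:ABP} fails by duality. From now on let $p<k$.

\emph{Step 1: The operators.}
Let $r_0=\infty$ and $r_n=2^{-n^2}$ for $n\geq1$. Let $\nu_j$ be the restriction of the L\'evy measure of $(-\Delta)^s$ to the union of the shells $\{r_{n+1}<|y|\leq r_n\}$ with $n\equiv j\pmod k$. Write $\bL=(L_1,\dots,L_k)$, and let $e_1,\dots,e_k$ be the standard basis of $\R^k$.

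Choose $\xi_n\in\R^N$ with $|\xi_n|=(r_nr_{n+1})^{-1/2}$. Fix $j$ and an integer $m\neq0$, and let $n\to\infty$ with $n\equiv j$. For $l\neq j$,
$$
\Psi_l(m\xi_n)\leq C\big(m^2|\xi_n|^2r_{n+1}^{2-2s}+r_n^{-2s}\big)=o(|\xi_n|^{2s}),
$$
and consequently $\Psi_j(m\xi_n)/|m\xi_n|^{2s}\to1$. Let $\chi\in C_0^\infty$, and let $q(\tau)=\sum_{m\neq0}q_me^{im\tau}$ be a real trigonometric polynomial. By \eqref{eq:Leibniz} and the Cauchy--Schwarz inequality,
$$
L_l(\chi e^{i\xi\cdot x})=\Psi_l(\xi)\chi e^{i\xi\cdot x}+O(1+|\xi|^s)
$$
uniformly in $x$. So the functions $w_n=\chi\sum_mq_m|m\xi_n|^{-2s}e^{im\xi_n\cdot x}$ satisfy
\begin{equation}\label{eq:waves}
w_n\to0,\qquad\bL w_n-\chi\,q(\xi_n\cdot x)\,e_j\to0\qquad\text{uniformly on }\R^N.
\end{equation}

\emph{Step 2: A separately convex function.}
For $z\in\R^k$ let
$$
\Phi(z)=\Big(\sum_j(z_j)_+-\Lam\sum_j(z_j)_-\Big)_+.
$$
This function is Lipschitz and nondecreasing in each variable. Let $J(z)$ be the least number $J\geq0$ with the following property: for every bounded open set $O$ and every $\eps>0$ there is $w\in C_0^\infty(O)$ such that
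\begin{equation}\label{eq:J}
|w|\leq\eps,\qquad|\bL w|\leq\eps\ \text{ outside }O,\qquad\int_O\Phi(z+\bL w)^p\dd x\leq J|O|+\eps.
\end{equation}
Clearly $J\leq\Phi^p$ and $J(2z)=2^pJ(z)$. We claim that
\begin{equation}\label{eq:sepconvex}
J(z)\leq\theta J(z^+)+(1-\theta)J(z^-)
\end{equation}
whenever $z=\theta z^++(1-\theta)z^-$, $0<\theta<1$, and $z^+-z^-$ is parallel to some $e_j$.

Let $\sigma$ be the $2\pi$-periodic function which equals $z_j^+-z_j$ on $(0,2\pi\theta)$ and $z_j^--z_j$ on $(2\pi\theta,2\pi)$. It has mean zero. Given $O$, let $O^+$ and $O^-$ be the open subsets of $O$ on which $\xi_n\cdot x$ lies, modulo $2\pi$, in the first and in the second interval. They cover $O$ up to a null set, and their measures tend to $\theta|O|$ and $(1-\theta)|O|$.

Approximate $\sigma$ in $L^p$ by a trigonometric polynomial $q$ of mean zero. Then approximate $1$ in $L^p(O)$ by $\chi\in C_0^\infty(O)$, and finally take $n$ large in \eqref{eq:waves}. We obtain $w\in C_0^\infty(O)$ which satisfies the first two conditions in \eqref{eq:J} and
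$$
\|z+\bL w-z^\pm\|_{L^p(O^\pm)}\leq\eps.
$$
Choose $w^\pm$ according to \eqref{eq:J} for $z^\pm$ and $O^\pm$, and let $\tilde w=w+w^++w^-$. Since $\Phi$ is Lipschitz and $|\bL w^\mp|\leq\eps$ on $O^\pm$,
$$
\|\Phi(z+\bL\tilde w)\|_{L^p(O^\pm)}\leq\big(J(z^\pm)|O^\pm|+\eps\big)^{1/p}+C\eps,
$$
where $C$ depends only on $k,\Lam,p$ and $|O|$. As $\eps$ is arbitrary, \eqref{eq:sepconvex} follows.

\emph{Step 3: Conclusion.}
Since $p<k$, we can fix $\delta\in(0,1)$ so small that $\theta=(1+\delta)/(2+\delta)$ satisfies $2^p\theta^k<1$. Let $\Lam=2k/\delta$. Let $z^{(j)}$ be the vector whose first $j$ entries equal $2$ and whose other entries equal $1$. Then
$$
z^{(j-1)}=\theta z^{(j)}+(1-\theta)z^-,
$$
where $z^-$ arises from $z^{(j)}$ by changing the $j$th entry to $-\delta$. Our choice of $\Lam$ gives $\Phi(z^-)=0$. Applying \eqref{eq:sepconvex} $k$ times, we get
$$
J(z^{(0)})\leq\theta^kJ(2z^{(0)})=2^p\theta^kJ(z^{(0)}),
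$$
and so $J(z^{(0)})=0$.

Take $u_0\in C_0^\infty(B_1)$ with $\max u_0>0$ and $L_ju_0\leq1$ for all $j$. Let $u=u_0+w$, with $w$ from \eqref{eq:J} for $z^{(0)}$ and $O=B_1$. Set $a_j=1$ where $L_ju\geq0$ and $a_j=\Lam$ elsewhere. Then
$$
(Lu)_+=\Phi(\bL u)\leq\Phi(z^{(0)}+\bL w).
$$
Thus $\|(Lu)_+\|^p_{L^p(B_1)}\leq\eps$, whereas $\max u\geq\max u_0-\eps$. Letting $\eps\to0$ shows that \eqref{eq:ABP} fails. \qed

\end{document}
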